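\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\title{An $h$-principle for nondegenerate $\Z/2$ harmonic $1$-forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which codimension two submanifolds of a closed manifold of dimension at least three are singular loci of nondegenerate $\Z/2$ harmonic $1$-forms for some metric. Every nonzero twisted cohomology class and every leading term is realized, by a form with finitely many ordinary zeros, all of Morse type. In particular, a link in $S^3$ occurs if and only if its determinant vanishes. We prove realization in families too, which determines the weak homotopy type of the space of all such metrics. As an application we find the least possible number of singular components on every closed manifold of dimension at least three.
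\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$, not necessarily orientable, and metrics are smooth on all of $M$. Let $Z\subset M$ be a nonempty closed submanifold of codimension two. Let $\I\to M\setminus Z$ be a real line bundle with structure group $\{\pm1\}$ and monodromy $-1$ around every meridian of $Z$. Put
\[
H=H^1(M\setminus Z;\I).
\]
This is the anti-invariant part of the first real cohomology of the branched double cover defined by $\I$. We identify a tubular neighbourhood of $Z$ with the normal bundle $N$, fix a Euclidean metric on $N$, and write $r$ for the fibre norm.

A \emph{nondegenerate $\Z/2$ harmonic $1$-form} on $(M,g)$ with singular locus $Z$ is a smooth, closed and coclosed, $\I$-valued $1$-form $v$ on $M\setminus Z$ such that
\[
c\,r^{1/2}\le |v|\le C\,r^{1/2}\quad\text{near }Z
\]
for some $c,C>0$. Equivalently, $v\in L^2$ and in Donaldson's expansion $v=d\re(Az^{1/2}+Bz^{3/2}+\cdots)$ \cite{Don} one has $A\equiv0$ and $B$ nowhere zero. Zeros of $v$ in $M\setminus Z$ are called \emph{ordinary}. An ordinary zero is \emph{Morse} if $v$ is transverse to the zero section there.

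There are two well-known necessary conditions for such a form to exist. First, $H\neq0$, by Hodge theory. Second, let $E\to Z$ be the real rank two bundle whose fibre at $t$ consists of the harmonic sections $\re(Bz^{3/2})$ of $\I$ over $N_t\setminus0$; if $N$ is oriented, then $E=N^{-3/2}$. Then $E$ must have a nowhere vanishing section. The second condition is automatic for $n=3$.

\subsection*{Previous results}
Haydys \cite{Hay} showed that a singular link $L$ in an integral homology sphere satisfies $\Delta_L(-1)=0$, and so has at least two components. This is the condition $H\ne0$.

Chen \cite{Chen} showed that a given nondegenerate form can be perturbed, together with the metric, so that its ordinary zeros are Morse. The same paper gives a pruning theorem: a rational homology $3$-sphere that carries a nondegenerate form carries one with two singular components. Both results assume that a nondegenerate form already exists. Chen, He and Yan \cite{CHY} developed these methods into a surgery theory, based on a two-valued version of Calabi's theorem \cite{Cal}.

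The strongest realization results that we know are the following.
\begin{itemize}
\item Chen, He and Salm \cite{CHS} realize every compact codimension two submanifold of $\R^n$ with trivial normal bundle, for a metric that is Euclidean at infinity. They insert such models into a small ball of a closed manifold that already carries a nonzero harmonic or $\Z/2$ harmonic $1$-form.
\item Chen and He \cite[Theorem 1.5]{CH} realize, in any closed oriented $3$-manifold, any two knots that lie in disjoint balls, with Morse ordinary zeros. In particular they realize all two-component split links in $S^3$.
\end{itemize}
Which singular loci can occur is asked in \cite[Question 1.3]{Chen} and \cite[Question 1.2]{CHS}. We answer this for nondegenerate forms on closed manifolds, with the metric allowed to vary.

\subsection*{New results}
A \emph{cone} is a smooth section $q$ of $\I$ over $N\setminus Z$ whose restriction to each fibre is $\re\zeta^{3/2}$ for some real linear isomorphism $\zeta:N_t\to\C$. Cones are the possible leading terms, described without reference to a metric. The space $\cQ$ of cones, with the $C^\infty$ topology, is homotopy equivalent to the space of nowhere vanishing sections of $E$ (\S\ref{ss:cones}).

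\begin{theorem}[Realization]\label{thm:real}
The pair $(Z,\I)$ carries a nondegenerate $\Z/2$ harmonic $1$-form for some metric on $M$ if and only if $H\ne0$ and $E$ has a nowhere vanishing section.

More precisely, let $h\in H\setminus\{0\}$, $q\in\cQ$ and $\varepsilon>0$. Let $g_0$ be any metric and $v_0$ the $L^2$ harmonic representative of $h$ for $g_0$. Let $V$ be a connected open neighbourhood of $Z$ with $h|_{V\setminus Z}\neq0$. Then there are a metric $g$ and a nondegenerate $\Z/2$ harmonic $1$-form $v$ on $(M,g)$ such that:
\begin{enumerate}
\item $[v]=h$, and $v=dq$ near $Z$;
\item $v$ has finitely many ordinary zeros, and they are Morse;
\item $g=g_0$ outside $V$, and $\|v-v_0\|_{L^2(g_0)}<\varepsilon$.
\end{enumerate}
\end{theorem}

One can take for $V$ an arbitrarily thin neighbourhood of the union of $Z$ and a suitable finite graph.

Let $\cN$ be the space of all pairs $(g,v)$ in which $v$ is a nondegenerate $\Z/2$ harmonic $1$-form on $(M,g)$ with the given $(Z,\I)$. We use the $C^\infty(M)$ topology for $g$ and the $C^\infty_{\rm loc}(M\setminus Z)$ topology for $v$. Since $v$ is determined continuously by $g$ and $[v]$, the subspace $\cN_h=\{[v]=h\}$ is simply a space of metrics with the $C^\infty$ topology. Near $Z$ we have $v=df$ for a unique section $f$, and the \emph{leading term} of $v$ is the cone
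\[
q(v)=\lim_{\lambda\to0}\lambda^{-3/2}f(\lambda\,\cdot\,).
\]

\begin{theorem}[$h$-principle]\label{thm:h}
The map
\[
\pi:\cN\longrightarrow (H\setminus\{0\})\times\cQ,\qquad (g,v)\longmapsto([v],q(v)),
\]
is a surjective Serre fibration with weakly contractible fibres. In particular, for every $h\ne0$ the space of metrics $\cN_h$ is weakly homotopy equivalent to the space of nowhere vanishing sections of $E$.
\end{theorem}

The global part of the argument does not need a smooth singular set. Call $(K,\I)$ \emph{admissible} if $K\subset M$ is a nonempty compact set of zero $(n-1)$-dimensional Hausdorff measure, and $\I\to M\setminus K$ is a line bundle with structure group $\{\pm1\}$ that is nontrivial on $G\setminus K$ for every open set $G$ containing a component of $K$.

\begin{theorem}[Extension of germs]\label{thm:germ}
Let $(K,\I)$ be admissible. Let $g_0$ be a metric on a neighbourhood $U$ of $K$, and $v_0$ a closed, coclosed, nowhere vanishing $\I$-valued $1$-form on $U\setminus K$. Suppose that a nonzero class $h\in H^1(M\setminus K;\I)$ restricts to $[v_0]$. Then there are a metric $g$ on $M$ and a closed and coclosed representative $v$ of $h$ with $(g,v)=(g_0,v_0)$ near $K$. The zeros of $v$ in $M\setminus K$ can be taken to be Morse and finite in number.
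\end{theorem}

In dimension three, Haydys's obstruction is therefore the only one.

\begin{corollary}\label{cor:links}
Let $n=3$ and let $L\subset M$ be a link with $m\geq1$ components.
\begin{enumerate}
\item $L$ is the singular locus of a nondegenerate $\Z/2$ harmonic $1$-form for some metric if and only if some double cover $\widehat M\to M$ branched exactly along $L$ has $b_1(\widehat M)>b_1(M)$.
\item If $M$ is an integral homology sphere, this holds if and only if $\Delta_L(-1)=0$.
\item If $M$ is orientable, $Z=L$ and $h\neq0$, then $\cN_h$ is weakly homotopy equivalent to $\Z^m\times(S^1)^m$. Its path components are classified by the $m$ winding numbers of the leading coefficient, and all values occur.
\end{enumerate}
\end{corollary}

\begin{corollary}[Optimal pruning]\label{cor:prune}\leavevmode
\begin{enumerate}
\item Every closed connected manifold of dimension $n\ge3$ carries, for some metric, a nondegenerate $\Z/2$ harmonic $1$-form with nonempty singular locus. The least possible number of components of such a locus is $1$ if $H^1(M;\Z/2)\ne0$, and $2$ otherwise.
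\item The torus link $T(4,4)\subset S^3$ is such a locus, but none of its nonempty proper sublinks is, for any metric.
\end{enumerate}
\end{corollary}

Part (2) shows that the additional assertion in \cite[Theorem 1.6]{Chen}, that the two components can be chosen among those of the original link, does not hold in general. Remark \ref{rem:seifert} confirms this independently of our theorems.

The hypothesis $n\ge3$ is necessary: four points in $S^2$ have $H\neq0$, but $S^2$ has no nonzero holomorphic quadratic differential. Also, $g$ cannot in general be $C^2$-close to $g_0$ in Theorem \ref{thm:real}, because positive Ricci curvature excludes these forms by the Bochner formula.

\subsection*{Method}
Start with a closed form in the class $h$ that is harmonic near $Z$, and regard the metric as an electrical conductivity. The failure of the form to be coclosed is a source of current. Since $h\ne0$, every point lies on loops of monodromy $-1$ along which the potential has a net increase. Curves have zero capacity when $n\ge3$, so an $L^2$-small change of the form makes the potential increase monotonically along finitely many arcs. Extra conductivity along these arcs then carries away almost all of the source. Adding conductivity preserves the lower ellipticity bound, so the remaining error is removed by a small correction. No Nash--Moser theorem is needed.

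Several ideas come from elsewhere. Building a flux out of positive loops is due to Calabi \cite{Cal}. That thin conducting fibres produce almost arbitrary nonlocal couplings in dimension three is known in homogenization theory; see Camar-Eddine and Seppecher \cite{CS}. Lemma \ref{lem:graft} is a version of the grafting in \cite{Chen}; compare \cite{CHY}. Lemma \ref{lem:morse} is a localized form of the transversality theorems of \cite{Hon,Chen}. Section \ref{sec:normal} uses standard conormal expansions, as in \cite{Maz,Don}. We prove all the versions that we need.

\section{Preliminaries}

A \emph{family} is indexed by $s$ in a compact metric space $S$ and consists of smooth objects depending continuously on $s$ in the $C^\infty_{\rm loc}$ topology of their domain. Norms and integrals refer to a fixed background metric on $M$, whose volume density identifies densities with functions.

\subsection{Conductivities}
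A \emph{conductivity} is a smooth positive definite section $\sigma$ of $\mathrm{Sym}^2TM$ with values in densities. A metric gives the conductivity $\sigma^{ij}=\sqrt{\det g}\,g^{ij}$. Since $n\geq3$, this is a bijection, with inverse $g=(\det\sigma)^{1/(n-2)}\sigma^{-1}$. We pass freely between $g$ and $\sigma$.

The \emph{defect} of a closed $\I$-valued $1$-form $v$ is $\rho=-\operatorname{div}(\sigma v)$. Thus
\[
\int\sigma(v,d\varphi)=\int\langle\rho,\varphi\rangle
\]
for compactly supported sections $\varphi$ of $\I$. The form is coclosed exactly when $\rho=0$, and we then call it \emph{$\sigma$-harmonic}. This condition is linear in $\sigma$.

\subsection{Primitives and Hodge theory}\label{ss:hodge}
Write $U_a=\{r<a\}$. Let $\chi_a$ be a cutoff supported in $U_a$, equal to $1$ on $U_{a/2}$, with $|d\chi_a|\le C/a$.

A circle has no cohomology with coefficients in the nontrivial flat line bundle. Hence $H^*(U_a\setminus Z;\I)=0$, and every closed $\I$-valued $1$-form has a unique primitive on $U_a\setminus Z$. We can therefore choose closed representatives $\alpha(h)$ of the classes $h\in H$, linear in $h$, that vanish on $U_1$. Primitives depend continuously on the form, because $f(x)=-\frac12\int_\gamma df$ for any loop $\gamma$ at $x$ with monodromy $-1$.

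An antiperiodic function satisfies $\int|u|^2d\theta\le4\int|\partial_\theta u|^2d\theta$. So if $du\in L^2$, then for $a\le1$
\begin{equation}\label{eq:hardy}
\|u/r\|_{L^2(U_a)}+\|d(\chi_au)\|_{L^2}\le C\|du\|_{L^2(U_a)},
\end{equation}
and the right side tends to $0$ with $a$. It follows that the sections of $\I$ with $du\in L^2$ form a Hilbert space with norm $\|du\|_{L^2}$, in which $C_c^\infty(M\setminus Z;\I)$ is dense. By the Lax--Milgram lemma, each class $h$ has a unique $L^2$ harmonic representative $\alpha(h)+du$. By elliptic estimates it depends continuously on $(g,h)$. It vanishes if $h=0$, so a nondegenerate form has nonzero class.

\subsection{Cones}\label{ss:cones}
If $q=\re\zeta^{3/2}$, then $2q^2=|\zeta|^3+\re\zeta^3$. Taking even and odd parts recovers $|\zeta|$ and $\re\zeta^3$. So $q$ determines $\zeta$ up to the group $\mathsf D$ of order six generated by conjugation and the cube roots of unity. Locally, $\zeta$ can be chosen smoothly along $Z$ and continuously in $q$. Fix a metric $g_Z$ on $Z$. Then
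\[
g_q=|d\zeta|^2+g_Z
\]
is a globally defined metric on $N$ that depends continuously on $q$. The form $dq$ is $g_q$-harmonic and nowhere zero on $N\setminus Z$.

There is a unique positive symmetric automorphism $P$ of $N$ of determinant one such that $|\zeta(\xi)|$ is fibrewise proportional to $|P\xi|$. Lift $P$ to $\I$ along the path $P^\lambda$, $0\le\lambda\le1$. Then $q=P^*q'$ for a unique nowhere vanishing section $q'$ of $E$. Thus $\cQ$ is the product of the contractible space of all such $P$ with the space of nowhere vanishing sections of $E$.

\section{The correction theorem}

In this section $(K,\I)$ is admissible and $Y=M\setminus K$. The measure condition on $K$ implies that $G\setminus K$ is connected for every connected open $G\subset M$.

\begin{theorem}\label{thm:corr}
Let $\sigma_s$ be a family of conductivities on $M$, and $v_s$ a family of closed $\I$-valued $1$-forms on $Y$, with defects $\rho_s$. Let $K\subset U\subset V\subset M$, with $U,V$ open and $V$ connected. Assume that:
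\begin{itemize}
\item every $v_s$ is $\sigma_s$-harmonic and nowhere zero on $U\setminus K$;
\item all $\rho_s$ are supported in one compact subset of $V$;
\item no $v_s$ is exact on $V\setminus K$.
\end{itemize}
Then for every $\varepsilon>0$ there are families of conductivities $\sigma_s^*$ and sections $u_s$ of $\I$ such that:
\begin{enumerate}
\item[(a)] $v_s+du_s$ is $\sigma_s^*$-harmonic on $Y$;
\item[(b)] $\sigma^*_s=\sigma_s$ and $u_s=0$ on a neighbourhood of $K$ independent of $s$;
\item[(c)] $\sigma_s^*=\sigma_s$ outside $V$, and $\|du_s\|_{L^2}<\varepsilon$;
\item[(d)] $\sigma_s^*=\sigma_s$ and $u_s=0$ for every $s$ with $\rho_s\equiv0$.
\end{enumerate}
\end{theorem}

\subsection{Currents along loops}
Let $B\subset Y$ be a coordinate ball and $e$ a flat unit section of $\I|_B$. A \emph{loop system} over $B$ consists of loops $\gamma_x:[0,1]\to Y$, based at $x\in B$ and with monodromy $-1$, such that $\gamma_x(t)$ is smooth on $B\times[t_i,t_{i+1}]$ for some fixed subdivision of $[0,1]$. We continue $e$ along each loop by parallel transport. The loop $\gamma_x$ is \emph{$v$-positive} if $\langle v(\dot\gamma_x),e\rangle>0$ everywhere, for both one-sided derivatives at the corners.

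\begin{lemma}\label{lem:loops}
Let $\gamma$ be a loop system over $B$, let $F\subset B$ be compact, and let $G\subset Y$ be an open set containing the loops $\gamma_x$, $x\in F$.
\begin{enumerate}
\item There is a linear map $a\mapsto J(a)$, from smooth functions supported in $F$ to smooth $\I$-valued vector fields supported in a fixed compact subset of $G$, such that $\|J(a)\|_{C^k}\le C_k\|a\|_{C^k}$ and
\begin{equation}\label{eq:J}
\int\langle d\varphi,J(a)\rangle=-\int a\,\langle\varphi,e\rangle\qquad\text{for all sections }\varphi\text{ of }\I.
\end{equation}
\item Suppose that $v_s$ is a family and that $\gamma_x$ is $v_s$-positive for all $x\in F$ and all $s$. Then we can arrange that $J(a)=\tau_s(a)v_s$. Here $\tau_s(a)$ is a smooth symmetric $2$-tensor supported in a fixed compact subset of $G$, linear in $a$, continuous in $(s,a)$, and positive semidefinite when $a\ge0$.
\end{enumerate}
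\end{lemma}

\begin{proof}
Compose the flows of finitely many vector fields spanning $TM$. This gives diffeomorphisms $\psi_y$, $y\in\R^m$, with $\psi_0=\id$, such that $y\mapsto\psi_y(p)$ is a submersion near $y=0$ for all $p\in M$. Put
\[
\Gamma_t(x,y)=\psi_{t(1-t)y}(\gamma_x(t)).
\]
Restrict $x$ to a small neighbourhood of $F$ and $y$ to a small ball. Then the loops $t\mapsto\Gamma_t(x,y)$ are based at $x$, lie in $G$ and have monodromy $-1$. In case (2) they are $v_s$-positive, by compactness. Each $\Gamma_t$ is a submersion: use the variable $y$ if $0<t<1$, and the variable $x$ if $t=0$ or $1$.

Choose a bump function $\beta\geq0$ of integral one on the $y$-ball, and put $\mu=\frac12a(x)\beta(y)\,dx\,dy$. Define
\[
J(a)=\int_0^1(\Gamma_t)_*\big(\dot\Gamma_t\otimes e\;\mu\big)\,dt,\qquad
\tau_s(a)=\int_0^1(\Gamma_t)_*\Big(\frac{\dot\Gamma_t\otimes\dot\Gamma_t}{\langle v_s(\dot\Gamma_t),e\rangle}\;\mu\Big)\,dt,
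\]
the second in case (2) only. Here $(\Gamma_t)_*$ is integration along the fibres of a submersion, applied to a compactly supported smooth density. It gives smooth tensors, with $C^k$ bounds uniform in $t$ on each interval of the subdivision.

The identity $\tau_s(a)v_s=J(a)$, the semidefiniteness and the continuity are immediate from the formulas. Since $e$ returns as $-e$,
\[
\int\langle d\varphi,J(a)\rangle=\int\Big(\int_0^1\frac{d}{dt}\langle\varphi(\Gamma_t),e\rangle\,dt\Big)\mu=-2\int\langle\varphi(x),e\rangle\,\mu .
\]
This is \eqref{eq:J}.
\end{proof}

\subsection{Grafting}\label{ss:graft}
Let $U'$ be an open neighbourhood of $K$ with $\overline{U'}\subset U$, all of whose components meet $K$. Put $W=U'\setminus K$. By admissibility, $\I$ is nontrivial on every component of $W$. Choose a compact connected smooth domain $X\subset Y$ with $M\setminus U'\subset\Int X$; its boundary is nonempty. Choose $\chi\in C_c^\infty(\Int X)$ equal to $1$ near $M\setminus U'$.

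\begin{lemma}\label{lem:graft}
Let $(\sigma_s,v_s)$ be a family of conductivities and closed forms, with $v_s$ harmonic and nowhere zero on $W$. There are constants $\delta_0,C_k>0$ and a compact set $F\subset W$, depending only on $U',X,\chi$ and the restriction of the family to $W$, with the following property.

Let $w_s$ be a family of sections over $X$ such that $\|w_s\|_{L^2}\le\delta_0$ and $v_s+dw_s$ is $\sigma_s$-harmonic on $\Int X$. Then $v_s+d(\chi w_s)$ is harmonic on $Y$ for a family of conductivities $\sigma_s+T_s$, where $\supp T_s\subset F$ and $\|T_s\|_{C^k}\le C_k\|w_s\|_{L^2}$.
\end{lemma}

\begin{proof}
We omit $s$. On $W\cap\Int X$ we have $\operatorname{div}(\sigma\,dw)=0$. Interior estimates therefore bound every $C^k$ norm of $\chi w$ on a given compact subset of $W$ by a multiple of $\|w\|_{L^2}$. The defect $\tilde\rho$ of $\tilde v=v+d(\chi w)$ is supported in the compact set $\supp d\chi\subset W$, and $\|\tilde\rho\|_{C^k}\le C_k\|w\|_{L^2}$.

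Every point of $W$ is the base of a loop in $W$ with monodromy $-1$. Conjugating this loop by coordinate segments gives a loop system near the point. Cover $\supp d\chi$ by finitely many of these, and apply Lemma \ref{lem:loops}(1) with a fixed partition of unity. We obtain a field $J$, linear in $\tilde\rho$ and supported in a fixed compact set $F\subset W$, with
\[
\int\langle d\varphi,J\rangle=-\int\langle\tilde\rho,\varphi\rangle,\qquad\|J\|_{C^k}\le C_k\|w\|_{L^2}.
\]
For small $\delta_0$, $|\tilde v|$ has a uniform positive lower bound on $F$. Put $\xi=\tilde v^\sharp/|\tilde v|^2$ near $F$ and
\[
T=J\otimes\xi+\xi\otimes J-\langle\tilde v,J\rangle\,\xi\otimes\xi .
\]
This is a single-valued symmetric tensor. It satisfies $T\tilde v=J$ and the stated bounds. Hence $\sigma+T$ is positive definite if $\delta_0$ is small, and the defect of $\tilde v$ for $\sigma+T$ is zero.
\end{proof}

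\subsection{Proof of Theorem \ref{thm:corr}}

\emph{Step 0: fixed choices.}
The double cover of $V\setminus K$ defined by $\I$ is connected. The lift of $v_s$ is not exact, since the odd part of a primitive would descend to a primitive of $v_s$. By compactness of $S$, there are finitely many loops in this cover such that each lifted $v_s$ has a nonzero period on one of them.

We can therefore choose a connected open set $\Omega\Subset V\setminus K$ such that $\I|_\Omega$ is nontrivial, no $v_s$ is exact on $\Omega$, and all $\rho_s$ are supported in one compact subset of $\Omega$. Choose $U',W,X,\chi$ as in \S\ref{ss:graft}, with $U'\cap\overline\Omega=\emptyset$.

Let $\delta>0$. Below, constants $C$ are independent of $\delta$ and $s$. Put $S_0=\{s:\rho_s\equiv0\}$.

\smallskip
\emph{Step 1: discarding zeros.}
If $v_s(x)=0$ and $\rho_s(x)\ne0$, then $\nabla v_s(x)\neq0$, so near $x$ the zeros of $v_s$ lie in a hypersurface. Hence $\rho_s=0$ almost everywhere on $\{v_s=0\}$.

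Let $\kappa$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\vartheta_s=\kappa(|\rho_s|^2|v_s|^2/\eta)$. As $\eta\downarrow0$, the continuous functions $s\mapsto\|(1-\vartheta_s)\rho_s\|_{L^2}$ decrease to $0$. By Dini's theorem we can fix $\eta$ so that they are less than $\delta$ for all $s$. The function $\vartheta$ is supported in the compact set
\[
\Sigma=\{(s,x):|\rho_s(x)|^2|v_s(x)|^2\ge\eta\}\subset S\times\Omega .
\]

\smallskip
\emph{Step 2: choosing the arcs.}
Let $(s_0,x_0)\in\Sigma$. Take a convex coordinate chart in $\Omega$ around $x_0$, and on it the flat unit section $e$ with $\langle\rho_{s_0}(x_0),e\rangle>0$. Since $v_{s_0}(x_0)\ne0$, there are points $p,p'$ in the chart such that $\langle v_{s_0},e\rangle$ is positive along the oriented segments $[x_0,p]$ and $[x_0,p']$.

The double cover of $\Omega$ is connected and the lift of $v_{s_0}$ has a nonzero period. So any two of its points are joined by paths on which the lift has arbitrarily large integral. Hence there is a smooth path $\ell:[0,1]\to\Omega$ from $p$ to $p'$ that transports $e$ to $-e$, such that
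\[
b(t)=\langle v_{s_0}(\dot\ell(t)),e(t)\rangle
\]
has positive integral. Here $e(t)$ is the transport of $e$ along $\ell$. By a homotopy near the endpoints we also arrange $b(0),b(1)>0$. Choose a positive smooth function that equals $b$ near $0$ and $1$ and has the same integral. It has the form $b+\dot c$ with $c\in C_c^\infty((0,1))$.

By continuity there are an open neighbourhood $O$ of $s_0$ and a ball $B\ni x_0$, relatively compact in the chart, such that for all $(s,x)\in\overline O\times\overline B$:
\begin{enumerate}
\item[(i)] $\langle\rho_s(x),e\rangle>0$;
\item[(ii)] $\langle v_s,e\rangle$ is positive along $[x,\ell(0)]$ and along $[x,\ell(1)]$;
\item[(iii)] $\langle v_s(\dot\ell(t)),e(t)\rangle+\dot c(t)>0$ for $t\in[0,1]$.
\end{enumerate}
Cover $\Sigma$ by finitely many such sets $O_j\times B_j$, with data $e_j,\ell_j,c_j$. Conditions (ii) and (iii) survive $C^1$-small perturbations of the paths, endpoints included. Since $n\ge3$, we may assume by general position that the $\ell_j$ are pairwise disjoint embedded arcs. The concatenations
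\[
\gamma_{j,x}=[x,\ell_j(0)]*\ell_j*[\ell_j(1),x]
\]
form a loop system over $B_j$ contained in $\Omega$.

\smallskip
\emph{Step 3: decomposing the defect.}
The compact set $\Lambda=\bigcup_k\ell_k(\supp c_k)$ contains no endpoint of any $\ell_j$. Let $B_j^{\rm bad}$ be the set of $x\in\overline{B_j}$ for which one of the two segments in $\gamma_{j,x}$ meets $\Lambda$. This set is closed. In the chart, it lies in the union of the rays from $\ell_j(0)$ and $\ell_j(1)$ through points of $\Lambda$. That union is contained in a smooth image of a $2$-manifold, so it has measure zero because $n\geq3$.

Split $\vartheta_s\rho_s$ by a partition of unity near $\Sigma$ subordinate to the sets $O_j\times B_j$. We build this partition by normalizing products of a continuous function of $s$ and a smooth function of $x$. Then multiply the $j$th term by a cutoff with values in $[0,1]$, compactly supported in $B_j\setminus B_j^{\rm bad}$ and equal to $1$ on $B_j$ outside a set of sufficiently small measure. We obtain
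\begin{equation}\label{eq:decomp}
\rho_s=\sum_ja_{j,s}\,e_j+R_s,\qquad\|R_s\|_{L^2}\le2\delta .
\end{equation}
Here $a_{j,s}$ is a family of smooth functions supported in a compact set $F_j\subset B_j\setminus B_j^{\rm bad}$. It vanishes for $s$ outside a compact subset of $O_j$, and it is nonnegative by (i).

\smallskip
\emph{Step 4: making the loops positive.}
Take tubular coordinates $(t,y)\in(0,1)\times\R^{n-1}$ along $\ell_j$, and put
\[
\phi_j=c_j(t)\,\omega(y)\,e_j(t),\qquad\omega\in C_c^\infty(\R^{n-1}),\quad\omega(0)=1 .
\]
A point has zero capacity in $\R^{n-1}$, since $n-1\ge2$. So both the support and the $H^1$ norm of $\omega$ can be made as small as we like. Choose them so that $\sum_j\|d\phi_j\|_{L^2}\le\delta$, and so that $\supp\phi_j\subset\Omega$ misses the other arcs and both segments of every $\gamma_{k,x}$ with $x\in F_k$. This is possible because those segments sweep out a compact set disjoint from $\Lambda$.

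By (i), $\overline{O_j}$ is disjoint from the closed set $S_0$. Choose continuous functions $\lambda_j:S\to[0,1]$ equal to $1$ on $\overline{O_j}$ and to $0$ on $S_0$. Set
\[
v_s'=v_s+\sum_j\lambda_j(s)\,d\phi_j .
\]
For $(s,x)\in\overline{O_j}\times F_j$, the loop $\gamma_{j,x}$ is $v_s'$-positive. On the first segment this is (ii), and on $\ell_j$ it is (iii). On the last segment it is (ii) again, because both the direction and the frame are reversed.

\smallskip
\emph{Step 5: adding conductivity.}
Apply Lemma \ref{lem:loops}(2) to $\gamma_j$, $F_j$, $G=\Omega$ and the family $(v_s')_{s\in\overline{O_j}}$. Define
\[
\sigma_s'=\sigma_s+\sum_j\tau_{j,s}(a_{j,s}),
\]
where the $j$th term is zero for $s\notin O_j$. This is a family of conductivities with
\begin{equation}\label{eq:mono}
\sigma_s'\ge\sigma_s .
\end{equation}
We have $(\sigma'_s,v_s')=(\sigma_s,v_s)$ outside $\Omega$, and everywhere if $s\in S_0$. By \eqref{eq:J} and \eqref{eq:decomp}, for $\varphi\in H^1_0(X;\I)$,
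\begin{equation}\label{eq:small}
\Big|\int\sigma_s'(v_s',d\varphi)\Big|=\Big|\int\sigma_s(v_s'-v_s,d\varphi)+\int\langle R_s,\varphi\rangle\Big|\le C\delta\|\varphi\|_{H^1}.
\end{equation}
The tensors $\tau_{j,s}$ may be very large, but they do not enter this bound.

\smallskip
\emph{Step 6: the exact solution.}
Let $w_s\in H_0^1(X;\I)$ solve the Dirichlet problem
\[
\int_X\sigma_s'(v_s'+dw_s,d\varphi)=0\qquad\text{for all }\varphi\in H_0^1(X;\I).
\]
By elliptic regularity, $w_s$ is a family of smooth sections. It vanishes for $s\in S_0$. The Poincar\'e inequality, \eqref{eq:mono} and \eqref{eq:small} give
\[
\|w_s\|_{H^1}^2\le C\int\sigma_s(dw_s,dw_s)\le C\int\sigma_s'(dw_s,dw_s)\le C\delta\|w_s\|_{H^1}.
\]
Thus $\|w_s\|_{H^1}\le C\delta$.

On $W$ we have $(\sigma_s',v_s')=(\sigma_s,v_s)$, so the constants of Lemma \ref{lem:graft} for the family $(\sigma'_s,v'_s)$ do not depend on $\delta$. For small $\delta$ that lemma applies and gives $T_s$. Put
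\[
\sigma_s^*=\sigma_s'+T_s,\qquad u_s=\sum_j\lambda_j(s)\phi_j+\chi w_s .
\]
Then (a), (b) and (d) hold by construction. The conductivity has changed only in $\Omega\cup W\subset V$, and $\|du_s\|_{L^2}\le C\delta$. So (c) holds for small $\delta$.\qed

\subsection{Morse zeros}

\begin{lemma}\label{lem:morse}
Let $v$ be $\sigma$-harmonic on $Y$ and nowhere zero on $U\setminus K$, where $U$ is a neighbourhood of $K$. There are arbitrarily $C^\infty$-small $T$ and $u$, compactly supported in $U\setminus K$ and $Y$ respectively, such that $v+du$ is $(\sigma+T)$-harmonic and has finitely many zeros in $Y$, all Morse.
\end{lemma}

\begin{proof}
Choose $U',X,\chi$ as in \S\ref{ss:graft}. Put $\mathcal L=\operatorname{div}(\sigma\,d\,\cdot)$, and let $\mathcal V$ be the space of smooth sections $w$ over $X$ with $\mathcal Lw=0$.

We claim that $w\mapsto dw(x)$ maps $\mathcal V$ onto $T_x^*M\otimes\I_x$ for each $x\in\Int X$. This is the usual Lax--Malgrange duality argument. If the claim fails, some nonzero functional $w\mapsto\langle dw(x),\xi\rangle$ vanishes on $\mathcal V$. Let $\mathcal G$ be the distribution with zero boundary values for which $\mathcal L\mathcal G$ is this functional; it is a derivative of the Dirichlet Green function at its pole. Green's formula gives $\int_{\partial X}\langle w,\partial_\nu\mathcal G\rangle=0$ for all $w\in\mathcal V$, where $\partial_\nu$ is the conormal derivative. The boundary values of $w$ are arbitrary, so $\mathcal G$ has zero Cauchy data and extends by zero as a solution across $\partial X$.

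A solution of a scalar second order elliptic equation with smooth real coefficients on a connected manifold vanishes if it vanishes on a nonempty open set \cite{Aro}. Hence $\mathcal G$ is supported at $x$. But $\mathcal L$ applied to a nonzero distribution supported at a point has order at least two, whereas $\mathcal L\mathcal G$ has order one. This proves the claim.

By compactness there are $w_1,\dots,w_m\in\mathcal V$ whose differentials span at every point of a neighbourhood of $M\setminus U'$. Let $w=\sum y_iw_i$. By Sard's theorem, $v+dw$ is transverse to zero on that neighbourhood for almost every $y\in\R^m$. For small $y$, the form $v+d(\chi w)$ has no zeros in $U'\setminus K$, because $v$ has none on the compact set $\overline{U'}\cap X$. So its zeros are Morse and lie in the compact set $M\setminus U'$. Take $u=\chi w$ and apply Lemma \ref{lem:graft}.
\end{proof}

\section{Proofs of Theorems \ref{thm:real} and \ref{thm:germ}}

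\begin{proof}[Proof of Theorem \ref{thm:real}]
A nondegenerate form has nonzero class by \S\ref{ss:hodge}, and its leading term is a cone (see \cite{Don} or Proposition \ref{prop:normal}). By \S\ref{ss:cones}, cones exist exactly when $E$ has a nowhere vanishing section. It remains to prove the precise statement.

Write $v_0=df_0$ near $Z$ and put
\[
v_1=v_0+d\big(\chi_a(q-f_0)\big),\qquad g_1=\chi_ag_q+(1-\chi_a)g_0 .
\]
By \eqref{eq:hardy}, we can choose $a$ so that $\overline{U_a}\subset V$ and $\|v_1-v_0\|_{L^2(g_0)}<\varepsilon/2$. The form $v_1$ represents $h$ and is $g_1$-harmonic outside $U_a$. On $U_{a/2}$ we have $(g_1,v_1)=(g_q,dq)$. Apply Theorem \ref{thm:corr} with $K=Z$, $U=U_{a/2}$ and $S$ a point. Then apply Lemma \ref{lem:morse} in a smaller neighbourhood of $Z$ on which the form is still $dq$. Both changes can be made arbitrarily small in $L^2$, and the resulting pair satisfies (1)--(3).
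\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:germ}]
Let $\alpha$ represent $h$, and write $v_0-\alpha=d\varphi$ on $U\setminus K$. Take $\chi\in C_c^\infty(U)$ equal to $1$ near $K$. Then $\alpha+d(\chi\varphi)$ represents $h$ and equals $v_0$ near $K$. Extend the germ of $g_0$ to a metric on $M$. Apply Theorem \ref{thm:corr} with $V=M$ and a smaller $U$, and then Lemma \ref{lem:morse}.
\end{proof}

\section{A normal form with parameters}\label{sec:normal}

For Theorem \ref{thm:h} we must interpolate between harmonic germs along $Z$. We do so by showing that every nondegenerate germ is smoothly equivalent to its leading term, continuously in parameters.

\begin{proposition}\label{prop:normal}
Let $(g_s,v_s)$ be a family in $\cN$, with primitives $f_s$ near $Z$. Then the leading terms $q_s=q(v_s)$ exist and form a family of cones. Moreover there are $a>0$ and a family of smooth fibre-preserving embeddings $\Phi_s:U_a\to N$ such that
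\[
\Phi_s=\id+O(r^2),\qquad f_s=\Phi_s^*q_s\ \text{ on }U_a\setminus Z .
\]
Here $\Phi_s^*\I$ is identified with $\I$ along the short segments from $\xi$ to $\Phi_s(\xi)$.
\end{proposition}

\begin{proof}
We omit $s$. Until Step 5 we work locally in $S\times Z$, with coordinates $t$ on $Z$ and a linear fibre coordinate $z=re^{i\theta}$. Let $\cA^b$ be the space of families $u$, defined for small $r>0$, such that
\[
|(r\partial_r)^i\partial_\theta^j\partial_t^\alpha u|\le C_{ij\alpha}\,r^b\quad\text{for all }i,j,\alpha,
\]
locally uniformly in $(s,t)$. Equivalently, all iterated derivatives of $u$ along smooth vector fields tangent to $Z$ are $O(r^b)$. So $\cA^b$ is invariant under families of smooth coordinate changes that preserve $Z$. The equation for $f$ is $\mathcal Lf:=\partial_i(\sigma^{ij}\partial_jf)=0$.

\smallskip
\emph{Step 1: $f\in\cA^0$.}
By \eqref{eq:hardy}, the equation holds weakly against compactly supported $H^1$ sections, even if their support meets $Z$. Testing with $\chi_1^2f$ bounds $\|df\|_{L^2(U_{1/2})}$ by the supremum of $|f|$ on $\supp d\chi_1$, hence uniformly in $s$.

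Translations in $t$ preserve $Z$ and $\I$. The difference quotient argument in the $t$ variables therefore gives, by induction on $|\alpha|$, uniform local $L^2$ bounds for $\nabla\partial_t^\alpha f$ up to $Z$. The inequality on circles from \S\ref{ss:hodge} then bounds $r^{-1}\partial^\alpha_tf$ in $L^2$.

The sections $f_\alpha=\partial_t^\alpha f$ satisfy the triangular system
\[
\operatorname{div}(\sigma\nabla f_\alpha)=-\sum_{\beta<\alpha}\binom{\alpha}{\beta}\operatorname{div}\big((\partial_t^{\alpha-\beta}\sigma)\nabla f_\beta\big).
\]
Let $\mathsf B$ be a ball whose radius is a quarter of the distance from its centre to $Z$. Rescaling $\mathsf B$ to unit size preserves the form of this system and the bounds on its coefficients. Interior estimates give
\[
\|r^k\nabla^kf_\alpha\|_{L^2(\mathsf B)}\le C\sum_{\beta\le\alpha}\|f_\beta\|_{L^2(2\mathsf B)}.
\]
Divide by $r$, square, and sum over a cover by such balls with bounded overlap. This bounds every $(r\partial_r)^i\partial_\theta^j\partial_t^\alpha f$ in $L^2(r^{-1}dr\,d\theta\,dt)$. Sobolev embedding on cubes of fixed size in the variables $(\log r,\theta,t)$ gives $f\in\cA^0$.

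\smallskip
\emph{Step 2: the model equation.} Let $\Delta$ be the Laplacian in $z$. We claim that for each integer $k\ge0$ and each real $\I$-valued $u$,
\begin{equation}\label{eq:model}
u\in\cA^k,\quad r^2\Delta u\in\cA^{k+1}\quad\Longrightarrow\quad u-\re(c\,z^{k+1/2})\in\cA^{k+1}
\end{equation}
for some family of smooth functions $c(t)$.

Rescale so that $u$ is defined for $x=\log r\le0$. Expand $u=\sum u_\nu e^{i\nu\theta}$ over $\nu\in\frac12+\Z$. For every $m$,
\[
u_\nu=O(|\nu|^{-m}r^k),\qquad(\partial_x-\nu)(\partial_x+\nu)u_\nu=O(|\nu|^{-m}r^{k+1}).
\]
For $\mu\in\frac12+\Z$, the operator $\partial_x-\mu$ has a right inverse of norm at most $2$ on $e^{(k+1)x}L^\infty$: integrate from $-\infty$ if $\mu<k+1$, and from $0$ otherwise. Hence
\[
u_\nu=c_\nu r^{|\nu|}+c_\nu'r^{-|\nu|}+O(|\nu|^{-m}r^{k+1}).
\]
The bound on $u_\nu$ forces $c'_\nu=0$ for all $\nu$, and $c_\nu=0$ for $|\nu|<k$. Evaluation at $r=1$ gives $c_\nu=O(|\nu|^{-m})$. Summing, we get $u=\re(c\,z^{k+1/2})+O(r^{k+1})$.

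The same argument applies to all derivatives of $u$ by $r\partial_r,\partial_\theta,\partial_t$, since these commute with $r^2\Delta$. So $\lambda^{-k-1/2}u(\lambda z,t)$ converges with all derivatives on annuli as $\lambda\to0$, at rate $O(\lambda^{1/2})$ and uniformly in $s$. This shows that $c$ is a family of smooth functions and proves \eqref{eq:model}.

\smallskip
\emph{Step 3: the leading term.}
After a fibrewise linear change of $z$, the normal $2\times2$ block of $(\sigma^{ij})$ is scalar along $Z$. Divide $\mathcal L$ by this scalar. Then $\mathcal L-\Delta$ consists of second $z$-derivatives with coefficients vanishing on $Z$, and of terms with at most one $z$-derivative. Hence
\begin{equation}\label{eq:gain}
r^2(\mathcal L-\Delta):\cA^k\to\cA^{k+1}.
\end{equation}
By Step 1, \eqref{eq:gain} and \eqref{eq:model}, $f\in\re(Az^{1/2})+\cA^1$. Since $df$ is bounded, $A=0$. Applying \eqref{eq:gain} and \eqref{eq:model} again, $f\in\re(Bz^{3/2})+\cA^2$. The lower bound on $|df|$ shows that $B$ is nowhere zero. Thus the leading terms exist and form a family of cones.

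Replace $z$ by $B^{2/3}z$ and renormalize $\mathcal L$. Then \eqref{eq:gain} still holds, and $f-\re z^{3/2}\in\cA^2$.

\smallskip
\emph{Step 4: the formal normal form.}
We construct homogeneous polynomials $P_j(z,\bar z)$ of degree $j\geq2$, whose coefficients are families of smooth functions of $t$, such that
\begin{equation}\label{eq:formal}
f-\re\zeta_k^{3/2}\in\cA^k,\qquad\zeta_k=z+P_2+\dots+P_{k-1}.
\end{equation}
The case $k=2$ is Step 3. Assume \eqref{eq:formal} and use $(\zeta,t)=(\zeta_k,t)$ as coordinates. Then \eqref{eq:gain} holds with $\Delta$ the Laplacian in $\zeta$. By the chain rule, $\mathcal L(\zeta^{3/2})=-\zeta^{-1/2}F$ for a smooth complex function $F$. So $u=f-\re\zeta^{3/2}\in\cA^k$ satisfies
\[
\mathcal Lu=\re(\zeta^{-1/2}F)\in\cA^{k-2}.
\]
Let $F_j$ be the part of degree $j$ of the Taylor series of $F$ in $(\zeta,\bar\zeta)$. For $j\le k-2$ the term $\re(\zeta^{-1/2}F_j)$ is homogeneous of degree less than $k-2$, so it vanishes. Together with \eqref{eq:gain}, this gives
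\[
r^2\big(\Delta u-\re(\zeta^{-1/2}F_{k-1})\big)\in\cA^{k+1}.
\]
For integers $i,j\geq 0$ we have
\[
\Delta(\zeta^{i+1/2}\bar\zeta^{\,j+1})=(4i+2)(j+1)\,\zeta^{i-1/2}\bar\zeta^{\,j}.
\]
So there is a homogeneous polynomial $Q$ of degree $k$ with $\Delta(\zeta^{1/2}Q)=\zeta^{-1/2}F_{k-1}$. Apply \eqref{eq:model} to $u-\re(\zeta^{1/2}Q)$, and absorb the resulting term $c\,\zeta^k$ into $Q$. We get
\[
f-\re\big(\zeta^{3/2}+\zeta^{1/2}Q(\zeta,\bar\zeta)\big)\in\cA^{k+1}.
\]
Put $P_k=\frac23Q(z,\bar z)$. The binomial expansion of $(\zeta+P_k)^{3/2}$ gives \eqref{eq:formal} for $k+1$: the errors have orders $k+\frac32$ and $2k-\frac12$, and both are at least $k+1$.

The $P_j$ are unique. Indeed, if two choices first differ in degree $j$, by $P$, then $\re(z^{1/2}P)=0$. The angular frequencies of $z^{1/2}P$ lie in $j+\frac12+2\Z$, and those of its conjugate lie in $j-\frac12+2\Z$. These sets are disjoint, so $P=0$.

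\smallskip
\emph{Step 5: the smooth normal form.}
Regard $P_j$ as a fibrewise polynomial map $N\to N$. Then \eqref{eq:formal} says that
\[
f-(\id+P_2+\dots+P_{k-1})^*q\in\cA^k,
\]
which does not refer to coordinates. By uniqueness, the $P_j$ are defined globally on $S\times Z$.

As in Borel's lemma, put $\Psi=\id+\sum_j\chi_{a_j}P_j$, using cutoffs $\chi_a=\chi_1(\cdot/a)$. Since $S$ is compact, we can let $a_j\to0$ so fast that the series converges in each $C^k$ norm uniformly in $s$. Then $R=f-\Psi^*q$ lies in every $\cA^k$.

Locally write $q=\re z^{3/2}$ and $\zeta=z\circ\Psi$. The function $R\zeta^{-3/2}$ is single valued. It extends across $Z$ to a family of smooth functions vanishing to infinite order. Put
\[
\zeta'=\zeta\,(1+R\zeta^{-3/2})^{2/3}.
\]
Then $\re(\zeta')^{3/2}=\re\zeta^{3/2}+R=f$. Changing $z$ by an element of $\mathsf D$ changes $\zeta'$ by the same element. So $z\circ\Phi=\zeta'$ defines the required map $\Phi$ globally, on a neighbourhood of $Z$ that is uniform in $s$.
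\end{proof}

\section{Proof of Theorem \ref{thm:h}}

The space $\cN$ is metrizable, and a convergent sequence together with its limit is a family. So $\pi$ is continuous by Proposition \ref{prop:normal}.

Let $D$ be the closed unit ball in $\R^k$, $k\ge0$. Let $s\mapsto(h_s,q_s)$ be a continuous map $D\to(H\setminus\{0\})\times\cQ$, and let $(\sigma_s,v_s)$, $s\in\partial D$, be a continuous lift to $\cN$. We show that the lift extends over $D$. This property, for all $k$, characterizes surjective Serre fibrations with weakly contractible fibres. It passes to the restriction $\cN_h\to\cQ$, which is therefore a weak homotopy equivalence. The last assertion of the theorem then follows from \S\ref{ss:cones}.

The case $k=0$ is Theorem \ref{thm:real}, so let $k\ge1$. For $s\neq0$ write $\bar s=s/|s|$. By compactness, all the germs below are defined on a common neighbourhood $U_a$ of $Z$, with $a<1$.

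\smallskip
\emph{The potentials near $Z$.}
For $s\in\partial D$, let $\Phi_s$ be given by Proposition \ref{prop:normal}. Extend it over $D$ by $\Phi_s=\id+|s|(\Phi_{\bar s}-\id)$ and $\Phi_0=\id$. Put $f_s=\Phi_s^*q_s$ for all $s\in D$. This family extends the given primitives. It has leading term $q_s$, and $|df_s|$ is comparable to $r^{1/2}$. The form $df_s$ is harmonic for the conductivity $\sigma_s^0$ of the metric $\Phi_s^*g_{q_s}$.

\smallskip
\emph{The conductivities near $Z$.}
For $s$ near $\partial D$, the cone $q_s$ is close to $q_{\bar s}$. So each of the six linear coordinates $\zeta$ of $q_{\bar s}$ on a fibre has a unique nearby coordinate $\zeta'$ of $q_s$. The map $\Xi_s=\zeta^{-1}\circ\zeta'$ does not depend on the choice of $\zeta$. It defines a family of automorphisms of $N$ with $\Xi_s^*q_{\bar s}=q_s$, equal to the identity for $s\in\partial D$.

The germs of diffeomorphisms $\Theta_s=\Phi_{\bar s}^{-1}\circ\Xi_s\circ\Phi_s$ satisfy $f_s=\Theta_s^*f_{\bar s}$. Hence $df_s$ is also harmonic for $\Theta_s^*\sigma_{\bar s}$. Choose a continuous function $\lambda:D\to[0,1]$, equal to $1$ on $\partial D$ and supported where $\Theta_s$ is defined. Put
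\[
\sigma_s^{\rm loc}=\lambda(s)\,\Theta_s^*\sigma_{\bar s}+(1-\lambda(s))\,\sigma_s^0 .
\]
Harmonicity is linear in the conductivity, so $df_s$ is $\sigma^{\rm loc}_s$-harmonic for all $s\in D$. For $s\in\partial D$ we have $\sigma_s^{\rm loc}=\sigma_s$.

\smallskip
\emph{Extension to $M$.}
Conductivities on $M$ form a convex set, so $(\sigma_s)_{s\in\partial D}$ extends to a family $(\tilde\sigma_s)_{s\in D}$. For $s\in\partial D$ write
\begin{equation}\label{eq:ext}
v_s=\alpha(h_s)+d(\chi_af_s)+d\varphi_s .
\end{equation}
By \S\ref{ss:hodge}, the sections $\varphi_s$ are unique, form a family, and vanish on $U_{a/2}\setminus Z$. Extend them by $\varphi_s=|s|\varphi_{\bar s}$ and $\varphi_0=0$. For all $s\in D$, define $v_s$ by \eqref{eq:ext} and put
\[
\sigma_s=\chi_a\sigma_s^{\rm loc}+(1-\chi_a)\tilde\sigma_s .
\]
This family extends the given one. We have $[v_s]=h_s\ne0$, and on $U_{a/2}\setminus Z$ the form $v_s=df_s$ is $\sigma_s$-harmonic and nowhere zero.

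\smallskip
\emph{Correction.}
Apply Theorem \ref{thm:corr} with $S=D$, $K=Z$, $U=U_{a/2}$ and $V=M$. By (a) and (b), the corrected family lies in $\cN$ and lifts $(h_s,q_s)$. By (d), it is unchanged over $\partial D$.\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:links}]
A rank two bundle over a circle has a nowhere vanishing section. The possible bundles $\I$ correspond to the double covers $\widehat M$ branched exactly along $L$, and $\dim H=b_1(\widehat M)-b_1(M)$. So (1) follows from Theorem \ref{thm:real}. For an integral homology sphere the cover is unique, and it is classical that $H_1(\widehat M;\Z)$ is infinite exactly when $\Delta_L(-1)=0$. This gives (2). If $M$ is orientable, then $E$ is trivial. Its nowhere vanishing sections form the space $C^\infty(L,\C^*)\simeq(\Z\times S^1)^m$, so (3) follows from Theorem \ref{thm:h}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:prune}]
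(1) Let $\Pi=\pi_1(M\setminus Z)$. Twisted $1$-cocycles on $\Pi$ are the same as actions of $\Pi$ on $\R$ by maps $x\mapsto\pm x+c$ whose signs are the monodromy of $\I$. The class in $H$ is nonzero exactly when the action has no fixed point.

Let $Z$ be the standard unlink of $m$ spheres $S^{n-2}$ in a ball. Then $\Pi$ is the free product of $\pi_1(M)$ and the free group on the $m$ meridians. For $m=2$, let $\pi_1(M)$ act trivially, and let the meridians act by the reflections in $0$ and $1$. If $H^1(M;\Z/2)\ne0$, take instead $m=1$. Let the meridian act by the reflection in $0$, and map $\pi_1(M)$ onto the group generated by the reflection in $1$.

In both cases we obtain a bundle $\I$ with $H\neq0$. In the standard framing, $\I$ is trivial along the parallel copies of $Z$, so $\re z^{3/2}$ is a cone. Theorem \ref{thm:real} gives the required forms.

Conversely, suppose that $Z$ is connected and $H\neq0$. Since $\Pi$ is finitely generated, some nonzero class is represented by an integer-valued cocycle. The image of the corresponding action is discrete, contains a reflection and has no fixed point. It is therefore the infinite dihedral group. Now $\pi_1(M)$ is the quotient of $\Pi$ by the normal closure of one meridian. The quotient of the infinite dihedral group by the normal closure of one reflection is $\Z/2$. So $\pi_1(M)$ maps onto $\Z/2$, and $H^1(M;\Z/2)\neq0$.

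(2) The link $T(m,m)$ consists of $m$ Hopf fibres. For $m\geq2$ its Alexander polynomial is $(t-1)(t^m-1)^{m-2}$, up to units. So $T(4,4)$ has determinant $0$. Its nonempty proper sublinks are the unknot, $T(2,2)$ and $T(3,3)$, with determinants $1$, $2$ and $4$. Apply Corollary \ref{cor:links}(2).
\end{proof}

\begin{remark}\label{rem:seifert}
Here is an explicit form that cannot be pruned to a two-component sublink. Let $M$ be the Seifert manifold over $S^2$ with unnormalized invariants $(3,1),(3,1),(3,1),(3,2)$, so that $|H_1(M;\Z)|=135$. Take a quadratic differential on $S^2$ with simple poles at the four cone points. In an orbifold chart $z=w^3$ it has a simple zero, since $dz^2/z=9w\,dw^2$. For a connection metric on $M$, the real part of its square root pulls back to a nondegenerate $\Z/2$ harmonic $1$-form, singular along the four exceptional fibres (compare \cite{HP}).

Since $|H_1(M;\Z)|$ is odd, the double cover branched along any two of these fibres is unique. It is induced by the double cover of $S^2$ branched at two points. So it is Seifert fibred over a sphere with nonzero Euler number, and has $b_1=0$. Thus $H=0$ for every two-component sublink.
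\end{remark}

\begin{thebibliography}{CHY}

\bibitem[Aro]{Aro} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem[Cal]{Cal} E. Calabi, \emph{An intrinsic characterization of harmonic one-forms}, in Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 101--117.

\bibitem[CS]{CS} M. Camar-Eddine and P. Seppecher, \emph{Closure of the set of diffusion functionals with respect to the Mosco-convergence}, Math. Models Methods Appl. Sci. 12 (2002), 1153--1176.

\bibitem[Che]{Chen} J. Chen, \emph{Perturbation and pruning of nondegenerate $\Z/2$ harmonic $1$-forms}, arXiv:2508.16187, version of August 2025.

\bibitem[CH]{CH} J. Chen and S. He, \emph{Examples of $\Z/2$-harmonic $1$-forms}, arXiv:2609.18915.

\bibitem[CHS]{CHS} J. Chen, S. He and W. A. Salm, \emph{Prescribed singular sets for $\Z/2$-harmonic $1$-forms on $\R^n$}, arXiv:2609.13059.

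\bibitem[CHY]{CHY} J. Chen, S. He and D. Yan, \emph{Calabi surgery for $\Z/2$ harmonic $1$-forms}, arXiv:2607.24281.

\bibitem[Don]{Don} S. Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. 72 (2021), 199--235.

\bibitem[Hay]{Hay} A. Haydys, \emph{Seiberg--Witten monopoles and flat $\mathrm{PSL}(2,\R)$-connections}, Adv. Math. 409 (2022), 108686.

\bibitem[HP]{HP} S. He and G. J. Parker, \emph{$\Z_2$-harmonic spinors and $1$-forms on connected sums and torus sums of $3$-manifolds}, arXiv:2407.10922.

\bibitem[Hon]{Hon} K. Honda, \emph{Transversality theorems for harmonic forms}, Rocky Mountain J. Math. 34 (2004), 629--664.

\bibitem[Maz]{Maz} R. Mazzeo, \emph{Elliptic theory of differential edge operators I}, Comm. Partial Differential Equations 16 (1991), 1615--1664.

\end{thebibliography}

\end{document}
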